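\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptionB}{\textbf{B}\hspace{-3pt}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Bone}{\textup{\textbf{B}1}}
\newcommand{\Btwo}{\textup{\textbf{B}2}}

\title{A free energy for the Kuramoto equation and convergence\\ at every coupling strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

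\begin{document}
\maketitle

\begin{abstract}
The mean-field Kuramoto equation with random frequencies is a McKean--Vlasov equation with neither confinement nor gradient structure. We construct a Lyapunov functional for its asymptotic dynamics which is valid at every coupling strength. If the frequency law is Gaussian, or any scale mixture of Gaussians, it applies to all reflection symmetric solutions. For scale mixtures of Cauchy laws no symmetry is needed. In both settings we prove that every solution with a density converges, up to rotations, either to the incoherent state or to Kuramoto's partially locked state. Above the critical coupling the second alternative holds for an open and dense set of initial densities, and it persists uniformly in time under small Brownian noise. The main step is to read the Gaussian average of a Riccati flow as a heat kernel. The sign of the dissipation then comes from a Feynman--Kac comparison of three Schr\"odinger operators.

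\medskip\noindent
\textbf{\textit{Mathematics Subject Classification:}} 34C15, 35Q83, 35B40, 60J65, 82C31
\end{abstract}

\section{Introduction}

This paper is about convergence to equilibrium, on both sides of a phase transition, for the nonlinear equation
\begin{equation}\label{eq:K}
\dot\theta_t=\omega+K\int_{\T\times\R}\sin(\theta'-\theta_t)\,\mu_t(\rmd\theta'\rmd\omega'),\qquad \mu_t=\mathrm{Law}(\theta_t,\omega),
\end{equation}
on $\T=\R/(2\pi\mathbb Z)$. Here $K>0$, and the frequency $\omega$ is a random variable with an even unimodal density $g$. Equation \eqref{eq:K} is the mean-field limit of the Kuramoto model \cite{Ku,La}. In terms of the \emph{order parameter} $z_t=\E[\rme^{i\theta_t}]$, its interaction term is $K\Im(z_t\rme^{-i\theta_t})$.

For McKean--Vlasov equations without confinement and without gradient structure, Durmus, Eberle, Guillin and Schuh \cite{DEGS} prove exponential convergence by a sticky coupling, under a smallness condition on the interaction. The noisy Kuramoto model with identical frequencies is their example on the torus. A global contraction forces uniqueness of the equilibrium, so such a method has to stop at or before the first phase transition. Beyond it, the usual tool is a free energy. For identical frequencies one is available and the dynamics is well understood \cite{GPP}; small disorder is treated perturbatively in \cite{GLP}. A constant drift $\omega$, however, is not a gradient on the circle. The formal energy $-\E[\omega\theta_t]-K|z_t|^2/2$, cf.\ \cite{vHW}, is unbounded below once some oscillators keep rotating, and for Gaussian $g$ this happens at every coupling.

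Kuramoto predicted that $z_t\to0$ for $K<K_c=2/(\pi g(0))$, and that for $K>K_c$ typical solutions approach a partially locked state, in which $|z|$ takes an explicit value $r_*>0$. The global validity of this picture is among the open problems in Strogatz's survey \cite{St}. The local theory is now well developed. It covers stability of incoherence and the bifurcation at $K_c$ \cite{Ch,FGG,Di}, and stability of the partially locked state \cite{MS,DFG}; see the review \cite{DF}. Global results are known in three situations. Dietert \cite{Di} proved global damping for $K<2/\int_0^\infty|\hat g|$, which is the whole subcritical range for the laws considered here. For compactly supported $g$, synchronization holds when $K$ is large in terms of the data \cite{CCHKK,MP}. For the Cauchy law the asymptotic dynamics reduces to an explicit ordinary differential equation \cite{OA08,OA09,DF}. For Gaussian frequencies and a general $K>K_c$, we know of no earlier result that excludes periodic or chaotic motion of $z_t$, even among reflection symmetric solutions.

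We prove Kuramoto's picture for every $K>0$ in two settings:
\begin{itemize}
\item $g$ is Gaussian, or a scale mixture of Gaussians, and the initial density is invariant under $(\theta,\omega)\mapsto(-\theta,-\omega)$;
\item $g$ is a scale mixture of Cauchy densities, and the initial density is arbitrary.
\end{itemize}
Theorem \ref{thm:main} states that
\[
\lim_{t\to\infty}|z_t|\in\{0,r_*\}
\]
for every such density, with no regularity or smallness condition, and that for $K>K_c$ the limit is $r_*$ on an open dense set. The result has limitations. Non-symmetric data with Gaussian frequencies remain open, we obtain no rate, and Brownian noise is covered only in the limit of small intensity.

The proof starts by replacing $Kz_t$ with an arbitrary forcing $h(t)$. After a transient, the order parameter is a functional $Z^h(t)$ of the past of $h$. We construct a second, bounded, functional $U^h$ such that
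\begin{equation}\label{eq:energy}
\int_{t_1}^{t_2}\Re\big(\bar h\,\dot Z^h\big)\,\rmd t\ \ge\ U^h(t_2)-U^h(t_1).
\end{equation}
Thus only a bounded amount of work can be extracted from the population, although every oscillator is driven by a constant torque. In the language of \cite{Wi}, $U^h$ is a storage function. When $h=KZ^h$, inequality \eqref{eq:energy} says that $U^h-K|Z^h|^2/2$ decreases.

For Cauchy mixtures \eqref{eq:energy} is a short computation. The Gaussian case is the core of the paper. A real forcing defines the two Schr\"odinger operators $-4\partial^2+h^2\mp2\dot h$, a Darboux pair in the sense of \cite{De}. We compare them with $-4\partial^2+h^2$, which does not occur in the dynamics. Gaussian averaging in $\omega$ inverts the Laplace transform in the spectral parameter, and \eqref{eq:energy} reduces to $\cosh\ge1$ under a Brownian expectation.

Several ingredients are classical. The Riccati description of the phases goes back to \cite{WS,OA08}. Attraction to the Ott--Antonsen manifold is studied in \cite{OA09,DF,KL}; our version uses hyperbolic contraction, as in the spectral theory of \cite{BP}. The link between Weyl functions and diffusions is part of Krein's theory, see \cite{SSV}. The passage from exact to approximate solutions is modelled on the Lyapunov argument for chain recurrent sets in \cite{Be}.

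Section \ref{sec:main} contains the convergence results. Section \ref{sec:forced} introduces the forced system and states \eqref{eq:energy} precisely. Section \ref{sec:noise} deals with stability uniformly in time. The proofs are collected in Section \ref{sec:proofs}.

\paragraph*{Notation}
We write $\hat g(\tau)=\int\rme^{i\omega\tau}g(\omega)\rmd\omega$. For $|x|\le1$, $P_x$ is the probability measure on $\T$ with $\int\rme^{il\theta}P_x(\rmd\theta)=x^l$ for all $l\ge1$. For $|x|<1$ we identify it with its density, the Poisson kernel. On the open unit disc we set
\[
\Delta(x,x')=\frac{|x-x'|}{\sqrt{(1-|x|^2)(1-|x'|^2)}}\ \ge\ |x-x'| .
\]
A function on $(\lambda_0,\infty)$ is \emph{completely monotone} if it is the Laplace transform of a positive measure on $[0,\infty)$. This class is closed under sums, products and finite pointwise limits. It contains $1/B$ whenever $B>0$ and $B'$ is completely monotone. See \cite[Chapters 1 and 3]{SSV}.

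\section{Long-time behaviour of the Kuramoto equation}\label{sec:main}

We work under one of two assumptions. Each specifies the frequency law and a set $\cX$ of initial densities, which we equip with the $L^1$ distance.

\begin{assumptionB}
There is a probability measure $m$ on $(0,\infty)$ such that
\begin{equation}\label{eq:mix}
g(\omega)=\int\frac{\rme^{-\omega^2/(2\sigma^2)}}{\sigma\sqrt{2\pi}}\,m(\rmd\sigma).
\end{equation}
The set $\cX$ consists of the probability densities $f$ on $\T\times\R$ with second marginal $g$ and $f(-\theta,-\omega)=f(\theta,\omega)$.
\end{assumptionB}

\begin{assumptionB}
There is a probability measure $m_C$ on $(0,\infty)$ such that
\[
g(\omega)=\int\frac{a}{\pi(a^2+\omega^2)}\,m_C(\rmd a).
\]
The set $\cX$ consists of all probability densities on $\T\times\R$ with second marginal $g$.
\end{assumptionB}

The Gaussian, Laplace, logistic, Student and symmetric stable laws are of the form \eqref{eq:mix}. Since the Cauchy law is among them, \eqref{eq:mix} also holds under \Btwo. Examples for \Btwo\ are $g\propto(1+|\omega|^b)^{-1}$ with $1<b\le2$. We allow $g(0)=\infty$, in which case $K_c=0$.

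Equation \eqref{eq:K} is well posed forward and backward in time, and $z$ depends continuously on the initial law, locally uniformly in time \cite{La}. By uniqueness $\cX$ is invariant, and $z_t$ is real under \Bone.

To describe the equilibria, set for $H\in\C$ and $\Re p>0$
\begin{equation}\label{eq:alphaH}
\alpha_H(p)=\frac{H}{p+\sqrt{p^2+|H|^2}},\qquad \pi_H(\rmd\theta\,\rmd\omega)=P_{\alpha_H(-i\omega)}(\rmd\theta)\,g(\omega)\rmd\omega ,
\end{equation}
where $\alpha_H$ is extended continuously to the imaginary axis. The measure $\pi_0$ is the \emph{incoherent state}. For $H\neq0$, the oscillators with $|\omega|\le|H|$ are locked at $\arg H+\arcsin(\omega/|H|)$, and the others rotate. The order parameter of $\pi_H$ is
\begin{equation}\label{eq:Psi}
\Psi(H)=H\int_{-1}^1\sqrt{1-x^2}\,g(|H|x)\,\rmd x ,
\end{equation}
and $\pi_H$ is stationary if $H=K\Psi(H)$. On $(0,\infty)$ the ratio $\Psi(H)/H$ decreases strictly from $1/K_c$ to $0$. Hence non-zero solutions exist exactly when $K>K_c$, and they form a circle $|H|=Kr_*$. These are Kuramoto's \emph{partially locked states}.

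\begin{theorem}[Convergence at every coupling]\label{thm:main}
Assume \Bone\ or \Btwo, and let $K>0$.
\begin{enumerate}
\item[(i)] For every initial density $f\in\cX$, either $z_t\to0$, or $K>K_c$ and $|z_t|\to r_*$. In both cases $\mu_t-\pi_{Kz_t}\to0$ weakly as $t\to\infty$.
\item[(ii)] If $K>K_c$, then the set $\cS$ of those $f\in\cX$ for which $|z_t|\to r_*$ is open and dense in $\cX$.
\end{enumerate}
\end{theorem}
\begin{proof}See Sections \ref{sec:pfconv} and \ref{sec:pfdense}.\end{proof}

Under \Bone\ it follows that $\mu_t$ converges to one of $\pi_0$ and $\pi_{\pm Kr_*}$. When the initial phase is independent of the frequency, the limit can be read off from $z_0$.

\begin{proposition}\label{prop:product}
Assume \Bone\ and $K>K_c$. Let $f(\theta,\omega)=f_0(\theta)g(\omega)$ with $f_0$ an even probability density. If $z_0=0$, then $z_t=0$ for all $t$. Otherwise $z_t\to\operatorname{sign}(z_0)\,r_*$.
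\end{proposition}
\begin{proof}See Section \ref{sec:pfproduct}.\end{proof}

\section{Forced oscillators and their energy balance}\label{sec:forced}

Let $\cH$ be the set of measurable functions $h:\R\to\C$ with $|h|\le K$, with the metric $\int\rme^{-|t|}|h-h'|\rmd t$. For $h\in\cH$ and $\Re p>0$ consider the Riccati equations
\begin{align}
\dot\alpha&=-p\alpha+\tfrac12(h-\bar h\alpha^2),\label{eq:R1}\\
\dot\beta&=-p\beta+\frac{|h|^2}{4p}(1-\beta)^2 .\label{eq:R2}
\end{align}
If $\dot\theta=\omega+\Im(h\rme^{-i\theta})$, then $\rme^{i\theta}$ solves \eqref{eq:R1} with $p=-i\omega$. So \eqref{eq:R1} describes oscillators with complex frequency. Equation \eqref{eq:R2} serves only for comparison.

\subsection{The response to a forcing}

\begin{lemma}\label{lem:riccati}
Each of \eqref{eq:R1} and \eqref{eq:R2} preserves the open unit disc, and any two solutions in the disc satisfy
\begin{equation}\label{eq:contr}
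\Delta(x_t,x_t')\le\rme^{-(t-s)\Re p}\Delta(x_s,x_s'),\qquad s\le t .
\end{equation}
The solutions started from $0$ at time $s$ converge, as $s\to-\infty$, to solutions $\alpha^h(t,p)$ and $\beta^h(t,p)$. These are holomorphic in $p$, uniformly continuous in $h\in\cH$ for fixed $(t,p)$, and
\begin{equation}\label{eq:bound}
\Delta(\alpha^h,0)\le K/\Re p,\qquad \Delta(\beta^h,0)\le K/\Re p .
\end{equation}
\end{lemma}
\begin{proof}See Section \ref{sec:pfdef}.\end{proof}

For $F$ holomorphic in $\Re p>0$ we put, whenever the integrals converge absolutely,
\begin{equation}\label{eq:avg}
\langle F\rangle_\sigma=\frac1{\sqrt{2\pi}}\int_\R F\big(\sigma(1+ix)\big)\,\rme^{(1+ix)^2/2}\,\rmd x,\qquad \langle F\rangle=\int\langle F\rangle_\sigma\,m(\rmd\sigma).
\end{equation}
If $F$ is bounded and continuous up to the imaginary axis, a shift of the contour gives
\begin{equation}\label{eq:shift}
\langle F\rangle=\int F(-i\omega)g(\omega)\,\rmd\omega .
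\end{equation}
The \emph{response} to $h$ is $Z^h(t)=\langle\alpha^h(t,\cdot)\rangle$. The \emph{stored energy} is
\begin{equation}\label{eq:U}
U^h(t)=\begin{cases}
\big\langle\, p\log(1-\alpha^h(t,p)^2)-2p\log(1-\beta^h(t,p))\,\big\rangle&\text{under \Bone, for real $h$},\\[4pt]
-\int a\log(1-|\alpha^h(t,a)|^2)\,m_C(\rmd a)&\text{under \Btwo}.
\end{cases}
\end{equation}
We check in Section \ref{sec:pfdef} that $Z^h(t)$ and $U^h(t)$ are bounded and continuous in $(h,t)$, and that $U^h$ is real.

\subsection{The energy inequality and complete solutions}

\begin{theorem}[Energy inequality]\label{thm:energy}
Assume \Bone\ or \Btwo. Let $h\in\cH$ be continuously differentiable with bounded derivative, and real under \Bone. Then \eqref{eq:energy} holds for all $t_1<t_2$. If equality holds for all $t_1<t_2$, then $h$ is constant.
\end{theorem}
\begin{proof}See Section \ref{sec:pfenergy}.\end{proof}

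A \emph{complete solution} is a continuous $h\in\cH$, real under \Bone, such that $h=KZ^h$ on $\R$. We define the \emph{free energy}
\[
\cF^h(t)=U^h(t)-\tfrac K2|Z^h(t)|^2,\qquad\text{and, for $K>K_c$,}\qquad \cF_*=\int_0^{Kr_*}\Big(\frac HK-\Psi(H)\Big)\rmd H<0 .
\]

\begin{proposition}\label{prop:complete}
Assume \Bone\ or \Btwo, and let $h$ be a complete solution. Then $\cF^h$ is non-increasing, and one of the following holds:
\begin{enumerate}
\item[(a)] $h\equiv0$ and $\cF^h\equiv0$;
\item[(b)] $K>K_c$, $h$ is a constant of modulus $Kr_*$, and $\cF^h\equiv\cF_*$;
\item[(c)] $K>K_c$, and $(|h(t)|,\cF^h(t))$ tends to $(0,0)$ as $t\to-\infty$ and to $(Kr_*,\cF_*)$ as $t\to\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}See Section \ref{sec:pfcomplete}.\end{proof}

\begin{remark}
In the proof of Theorem \ref{thm:main}, reflection symmetry is needed only for Theorem \ref{thm:energy}. For complex $h$, the Darboux pair is replaced by a Schr\"odinger operator with a matrix potential whose values do not commute. The pathwise inequality used in Lemma \ref{lem:FK} is then lost.
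\end{remark}

\section{Uniform in time stability}\label{sec:noise}

For $D\ge0$ consider the McKean--Vlasov diffusion
\begin{equation}\label{eq:KD}
\rmd\theta_t=\big[\omega+K\Im(z_t\rme^{-i\theta_t})\big]\rmd t+\sqrt{2D}\,\rmd B_t,\qquad z_t=\E[\rme^{i\theta_t}],
\end{equation}
where $B$ is a standard Brownian motion independent of $(\theta_0,\omega)$.

\begin{theorem}\label{thm:stab}
Assume \Bone\ or \Btwo, and let $K>K_c$. Let $z$ be the order parameter of \eqref{eq:K} with initial density $f\in\cS$. Let $z^n$ be that of \eqref{eq:KD} with initial density $f_n\in\cX$ and intensity $D_n\ge0$. If $f_n\to f$ and $D_n\to0$, then
\[
\lim_{n\to\infty}\ \sup_{t\ge0}\big||z^n_t|-|z_t|\big|=0 .
\]
\end{theorem}
\begin{proof}See Section \ref{sec:pfstab}.\end{proof}

\section{Proofs}\label{sec:proofs}

Section \ref{sec:pfdef} constructs the functionals. Section \ref{sec:pf3} proves the energy inequality and classifies the complete solutions. Section \ref{sec:pf2} shows that solutions of \eqref{eq:K} and \eqref{eq:KD} are close to complete solutions at large times, and deduces the remaining results.

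\subsection{Construction of the functionals}\label{sec:pfdef}

\begin{proof}[Proof of Lemma \ref{lem:riccati}]
Using $\bar\beta(1-\beta)^2=(1-|\beta|^2)(1-\beta)-|1-\beta|^2$ and $\Re(1/p)>0$, we find
\begin{align}
\tfrac{\rmd}{\rmd t}|\alpha|^2&=-2|\alpha|^2\Re p+(1-|\alpha|^2)\Re(\bar h\alpha),\label{eq:mod1}\\
\tfrac{\rmd}{\rmd t}|\beta|^2&\le-2|\beta|^2\Re p+(1-|\beta|^2)\,|h|^2\Re\frac{1-\beta}{2p}.\label{eq:mod2}
\end{align}
Both right-hand sides are negative at points $x$ of the disc with $\Delta(x,0)\ge K/\Re p$. So the disc is invariant, and solutions started from $0$ obey \eqref{eq:bound}.

Write either equation as $\dot x=v(t,x)$. Since $v$ is quadratic in $x$, the derivative of $\log\Delta(x_t,x'_t)^2$ is the sum of
\[
\Re\partial_xv(t,x_t)+\frac{\frac{\rmd}{\rmd t}|x_t|^2}{1-|x_t|^2}
\]
and the same expression for $x'_t$. Here $\partial_xv$ equals $-p-\bar h\alpha$, respectively $-p-|h|^2(1-\beta)/(2p)$. By \eqref{eq:mod1} and \eqref{eq:mod2}, each summand is at most $-\Re p$. This proves \eqref{eq:contr}.

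Consequently, at time $t$, the solution started from $0$ at time $t-L$ is within $(K/\Re p)\rme^{-L\Re p}$ of every solution started from $0$ earlier. It is holomorphic in $p$. By Gr\"onwall's lemma it is a Lipschitz function of $h\in L^1(t-L,t)$. Letting $L\to\infty$ gives the remaining claims.
\end{proof}

The construction commutes with time shifts, and $\alpha^{ch}=c\alpha^h$ for constants $|c|=1$. By dominated convergence, $h\mapsto Z^h(0)$ is bounded and uniformly continuous. By \eqref{eq:bound},
\begin{equation}\label{eq:bounds2}
|\dot\alpha^h|\le\frac{2K|p|}{\Re p},\qquad |p\log(1-x)|\le\frac{2K|p|}{\Re p}\quad\text{for }x\in\{(\alpha^h)^2,\,|\alpha^h|^2,\,\beta^h\},
\end{equation}
because $|\log(1-x)|\le\log\frac{1+|x|}{1-|x|}=2\operatorname{arsinh}\Delta(x,0)$. On the contour in \eqref{eq:avg}, the ratio $|p|/\Re p=|1+ix|$ does not depend on $\sigma$. Hence $U^h(t)$ is bounded and continuous in $(h,t)$. For the same reason, $Z^h$ is continuously differentiable with bounded derivative when $h$ is continuous. For real $h$, the functions $\alpha^h$ and $\beta^h$ are real for real $p$, so $U^h$ is real. Under \Btwo, apply \eqref{eq:shift} and Poisson's formula to the solutions started at time $s$, and let $s\to-\infty$. This gives
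\begin{equation}\label{eq:ZC}
Z^h(t)=\int\alpha^h(t,a)\,m_C(\rmd a).
\end{equation}

\subsection{Proofs for Section \ref{sec:forced}}\label{sec:pf3}

\subsubsection{Proof of Theorem \ref{thm:energy}}\label{sec:pfenergy}

We first identify the Gaussian average as an inverse Laplace transform in the variable $\lambda=p^2$.

\begin{lemma}\label{lem:laplace}
Let $F$ be holomorphic in $\Re p>0$ and polynomially bounded in each half-plane $\Re p\ge a>0$. Suppose that $F(\sqrt\lambda)=\int\rme^{-\lambda u}\nu(\rmd u)$ for large real $\lambda$, where $\nu$ is a positive measure on $[0,\infty)$. Then $\nu$ has a real analytic density $\nu_F\ge0$ on $(0,\infty)$, and
\[
\langle pF\rangle_\sigma=\sqrt{\pi/2}\;\sigma^{-1}\,\nu_F\big(1/(2\sigma^2)\big)\ \ge\ 0\qquad\text{for all }\sigma>0 .
\]
\end{lemma}

\begin{proof}
Fix $a>0$. Choose an integer $j\ge2$ such that $\lambda^{-j}F(\sqrt\lambda)=O(|\lambda|^{-2})$ on $\{p^2:\Re p\ge a\}$. For large $\Re\lambda$, this function is the Laplace transform of the $j$-fold primitive of $\nu$. That primitive is therefore given at $u>0$ by $(2\pi i)^{-1}\int\rme^{u\lambda}\lambda^{-j}F(\sqrt\lambda)\rmd\lambda$ along a vertical line. We may move the line to the parabola $\{p^2:\Re p=a\}$, since $\rme^{u\lambda}$ is bounded in between. On the parabola the integrand decays exponentially in $|\lambda|$. Differentiating $j$ times in $u$ yields the density
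\[
\nu_F(u)=\frac1{\pi i}\int_{\Re p=a}\rme^{up^2}pF(p)\,\rmd p ,
\]
which is holomorphic in $\Re u>0$. Now take $a=\sigma$ and $u=1/(2\sigma^2)$, and compare with \eqref{eq:avg}.
\end{proof}

Let $h\in\cH$ be real and continuously differentiable with bounded derivative. We drop the superscript $h$ and set
\begin{equation}\label{eq:N}
N_{\pm1}=p\,\frac{1\pm\alpha}{1\mp\alpha}\mp h,\qquad N_0=p\,\frac{1+\beta}{1-\beta},\qquad S=\frac{N_1+N_{-1}}2=p\,\frac{1+\alpha^2}{1-\alpha^2}.
\end{equation}
By \eqref{eq:R1}, the functions $M=N_{\pm1}\pm h$ satisfy $\dot M=(p^2-M^2)/2\pm hM$. Together with \eqref{eq:R2} this gives
\begin{equation}\label{eq:weyl}
2\dot N_\kappa=p^2+V_\kappa-N_\kappa^2,\qquad V_\kappa=h^2-2\kappa\dot h,\qquad\kappa\in\{-1,0,1\}.
\end{equation}
So $N_\kappa$ is a Weyl function of $-4\partial^2+V_\kappa$. Finally let
\begin{equation}\label{eq:deltaG}
\delta=N_0-S=\frac{2p(\beta-\alpha^2)}{(1-\beta)(1-\alpha^2)},\qquad G=\frac1{(p+S)(p+N_0)}=\frac{(1-\alpha^2)(1-\beta)}{4p^2}.
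\end{equation}
By \eqref{eq:bound}, both functions satisfy the growth condition of Lemma \ref{lem:laplace}.

\begin{lemma}\label{lem:FK}
There is $\lambda_0$ such that, for every $t$, the functions $\lambda\mapsto\delta(t,\sqrt\lambda)$ and $\lambda\mapsto G(t,\sqrt\lambda)$ are completely monotone on $(\lambda_0,\infty)$. Both tend to $0$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:bound} we can choose $\lambda_0>0$ such that $N_\kappa\ge0$ and $\lambda+V_\kappa\ge0$ at all times, whenever $p=\sqrt\lambda$ with $\lambda>\lambda_0$. For $x\le t$ put
\[
\varphi_\kappa(x)=\exp\Big(-\frac12\int_x^tN_\kappa(s,p)\,\rmd s\Big)\in(0,1].
\]
Then $\varphi_\kappa(t)=1$, and $4\varphi_\kappa''=(\lambda+V_\kappa)\varphi_\kappa$ by \eqref{eq:weyl}. Let $X$ be a Brownian motion with generator $4\partial^2$ started at $x<t$, and let $\tau$ be its hitting time of $t$. Optional stopping of a bounded martingale gives
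\[
\varphi_\kappa(x)=\E_x\Big[\exp\Big(-\lambda\tau-\int_0^\tau V_\kappa(X_u)\,\rmd u\Big)\Big].
\]
Moreover $N_\kappa(t,p)=\lim_{x\uparrow t}2(1-\varphi_\kappa(x))/(t-x)$. Therefore
\begin{equation}\label{eq:cosh}
\delta(t,\sqrt\lambda)=\lim_{x\uparrow t}\frac2{t-x}\,\E_x\Big[\rme^{-\lambda\tau}\,\rme^{-\int_0^\tau h(X_u)^2\rmd u}\Big(\cosh\Big(2\int_0^\tau\dot h(X_u)\,\rmd u\Big)-1\Big)\Big].
\end{equation}
The factor multiplying $\rme^{-\lambda\tau}$ is non-negative and does not depend on $\lambda$. So $\delta$ is a limit of completely monotone functions.

Each $\varphi_\kappa(x)$ is completely monotone in $\lambda$. Hence $\sqrt\lambda+2(1-\varphi_\kappa(x))/(t-x)$ is positive and has a completely monotone derivative. The same holds for its average over $\kappa=\pm1$. Taking reciprocals and letting $x\uparrow t$ shows that $1/(p+N_0)$ and $1/(p+S)$ are completely monotone, and so is their product $G$.

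For real $p$ we have $\alpha^2\le K^2/p^2$, and $0\le\beta\le K^2/(4p^2)$ by \eqref{eq:R2}. Thus $\delta=O(1/p)$ and $G=O(1/p^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy} under \Bone]
From \eqref{eq:R1}, \eqref{eq:R2} and \eqref{eq:N},
\begin{gather*}
\frac{h\dot\alpha}{p}=-h\alpha+\frac{h^2}{p+S},\qquad
\frac{\rmd}{\rmd t}\log(1-\alpha^2)=S-p-h\alpha,\\
-2\frac{\rmd}{\rmd t}\log(1-\beta)=p-N_0+\frac{h^2}{p+N_0}.
\end{gather*}
Subtracting the last two identities from the first and multiplying by $p$, we obtain
\begin{equation}\label{eq:identity}
h\dot\alpha-\frac{\rmd}{\rmd t}\Big[p\log(1-\alpha^2)-2p\log(1-\beta)\Big]=p\,\delta+h^2\,p\,\delta G .
\end{equation}
We integrate over $[t_1,t_2]$, apply $\langle\cdot\rangle_\sigma$, and then integrate with respect to $m$. The last step is allowed because, by \eqref{eq:bounds2}, the integrated left-hand side is bounded uniformly in $\sigma$. The result is
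\begin{equation}\label{eq:diss}
\int_{t_1}^{t_2}h\dot Z^h\,\rmd t-U^h(t_2)+U^h(t_1)=\int\!\!\int_{t_1}^{t_2}\Big(\langle p\delta\rangle_\sigma+h^2\langle p\,\delta G\rangle_\sigma\Big)\rmd t\;m(\rmd\sigma).
\end{equation}
Both terms on the right are non-negative by Lemmas \ref{lem:laplace} and \ref{lem:FK}. This proves \eqref{eq:energy}.

Suppose now that \eqref{eq:diss} vanishes for all $t_1<t_2$. By continuity in $t$, there is $\sigma$ such that $h^2\langle p\,\delta G\rangle_\sigma=0$ at all times. Fix $t$ with $h(t)\ne0$, and assume that $\delta(t,\cdot)\not\equiv0$. The measures representing $\delta$ and $G$ are non-zero. They have no atom at $0$, since both functions vanish at infinity. So the analytic densities $\nu_\delta$ and $\nu_G$ are positive almost everywhere. The measure representing $\delta G$ is their convolution, and hence
\[
\nu_{\delta G}(u)\ge\int_{u/3}^{2u/3}\nu_\delta(v)\,\nu_G(u-v)\,\rmd v>0 .
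\]
The first inequality holds for almost every $u>0$, and then for every $u>0$ by continuity. This contradicts $\langle p\,\delta G\rangle_\sigma=0$. Thus $\delta(t,\cdot)\equiv0$.

Fix a real $p>\sqrt{\lambda_0}$, so that $\delta\ge0$ at all times, and put $q=2p\alpha/(1-\alpha^2)$. Then $S^2=p^2+q^2$, $\dot\alpha=(1-\alpha^2)(h-q)/2$ and $\dot S=q(h-q)$. With \eqref{eq:weyl} we get
\[
2\dot\delta=-(N_0+S)\,\delta+(h-q)^2 .
\]
Since $\delta(t,p)=0$, it follows that $h=q$ on $(-\infty,t]$. There $\alpha$ is constant, and so are $q$ and $h$. This holds for every $t$ with $h(t)\neq0$. Hence $h$ takes at most one non-zero value, and being continuous it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy} under \Btwo]
For $a>0$ write $\alpha=\alpha^h(t,a)$ and $y=h-2a\alpha/(1-|\alpha|^2)$. Then \eqref{eq:R1} reads $\dot\alpha=(y-\bar y\alpha^2)/2$, and
\[
\Re(\bar h\dot\alpha)+\frac{\rmd}{\rmd t}\,a\log(1-|\alpha|^2)=\Re(\bar y\dot\alpha)\ \ge\ \tfrac12(1-|\alpha|^2)|y|^2 .
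\]
Integrating in $t$ and $a$ and using \eqref{eq:ZC} gives \eqref{eq:energy}. If equality always holds, then $y\equiv0$ for some $a$. Then $\alpha$ is constant, and so is $h=2a\alpha/(1-|\alpha|^2)$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:complete}}\label{sec:pfcomplete}

\begin{proof}
Consider first a constant forcing $H\ge0$. The point $\alpha_H(p)$ lies in the open disc and satisfies $H(1-\alpha_H^2)=2p\alpha_H$. So $\alpha_H$ and $\alpha_H^2$ are stationary for \eqref{eq:R1} and \eqref{eq:R2}. By \eqref{eq:contr}, $\alpha^H=\alpha_H$ and $\beta^H=\alpha_H^2$. Differentiation in $H$ shows that
\[
-p\log(1-\alpha_H^2)=H\alpha_H-\int_0^H\alpha_{H'}\,\rmd H' .
\]
Under either assumption, therefore, $Z^H=\Psi(H)$ and $U^H=H\Psi(H)-\int_0^H\Psi$. By rotation invariance, the constant complete solutions are those in (a) and (b), with the stated free energies.

Any complete solution $h=KZ^h$ is continuously differentiable with bounded derivative, and $\Re(\bar h\dot Z^h)$ is the derivative of $K|Z^h|^2/2$. By Theorem \ref{thm:energy}, $\cF^h$ is non-increasing, and it is constant only if $h$ is constant.

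Let $h$ be non-constant. Then the limits $\cF^h(-\infty)>\cF^h(\infty)$ exist. The shifts $h(t+\cdot)$ are precompact for locally uniform convergence. Each of their limit points as $t\to\pm\infty$ is a complete solution with constant free energy $\cF^h(\pm\infty)$, so it is of type (a) or (b). The two values differ and $\cF_*<0$. This gives (c).
\end{proof}

\subsection{Proofs for Sections \ref{sec:main} and \ref{sec:noise}}\label{sec:pf2}

\subsubsection{Loss of memory and approximate solutions}

Let $\cH_0$ be the set of $h\in\cH$ that vanish at negative times. For $h\in\cH_0$, let $\theta^h_t(\theta,\omega)$ be the solution of $\dot\theta=\omega+\Im(h\rme^{-i\theta})$ with initial value $\theta$. Let $A(t,p,x)$ be the solution of \eqref{eq:R1} with $A(0,p,x)=x$. By \eqref{eq:mod1}, $|A|\le1$ for $\Re p\ge0$ and $|x|\le1$. The function $A(t,\cdot,\cdot)$ is continuous on this set and holomorphic in its interior. We have $\rme^{i\theta_t^h}=A(t,-i\omega,\rme^{i\theta})$ and $\alpha^h(t,p)=A(t,p,0)$. The latter formula extends $\alpha^h$ to the imaginary axis.

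\begin{lemma}\label{lem:mixing}
Let $f\in L^1(\T\times\R;\C)$ and $l\ge1$.
\begin{enumerate}
\item[(a)] As $t\to\infty$, $\int\big(\rme^{il\theta^h_t}-\alpha^h(t,-i\omega)^l\big)f\,\rmd\theta\rmd\omega\to0$ uniformly in $h\in\cH_0$.
\item[(b)] Let $h_n\in\cH_0$ and $t_n\to\infty$. If $h_n(t_n+\cdot)$ converges in $\cH$ to a constant $H$, then
\[
\int\big(\exp(il\theta^{h_n}_{t_n})-\alpha_H(-i\omega)^l\big)f\,\rmd\theta\rmd\omega\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both expressions are linear in $f$ and bounded by $2\|f\|_{L^1}$. The products of Poisson kernels
\[
f(\theta,\omega)=P_x(\theta)\,\frac{\Re p}{\pi|p+i\omega|^2},\qquad|x|<1,\ \Re p>0,
\]
span a dense subspace of $L^1$, so it suffices to consider these. By Poisson's formula in both variables, the integral in (a) equals $A(t,p,x)^l-A(t,p,0)^l$. By \eqref{eq:contr} its modulus is at most $l\Delta(x,0)\rme^{-t\Re p}$. The integral in (b) differs from that in (a) by $\alpha^{h_n}(t_n,p)^l-\alpha_H(p)^l$, which tends to $0$ by Lemma \ref{lem:riccati}.
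\end{proof}

To a solution of \eqref{eq:KD} with $D\in[0,1]$ and initial density in $\cX$ we associate the \emph{forcing} $h=Kz\mathbf 1_{[0,\infty)}\in\cH_0$. It is real under \Bone. All these forcings share a modulus of continuity on $[0,\infty)$, because
\[
|z_t-z_s|\le\int\min\{2,(|\omega|+K)|t-s|\}\,g(\omega)\rmd\omega+\sqrt{2|t-s|}.
\]

The next proposition says that a solution which is away from incoherence at a late time does not return to it.

\begin{proposition}\label{prop:noreturn}
Let $f_n\to f$ in $\cX$ and $D_n\to0$, let $h_n$ be the corresponding forcings, and let $t_n\to\infty$.
\begin{enumerate}
\item[(a)] Every subsequence of $h_n(t_n+\cdot)$ has a further subsequence which converges locally uniformly to a complete solution.
\item[(b)] If $\liminf_n|h_n(t_n)|>0$, then $K>K_c$, and $|h_n(u_n)|\to Kr_*$ whenever $u_n-t_n\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
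(a) Put $b=\sqrt{2D_n}B$. Given $b$, the process $\theta_t-b_t$ solves the equation without noise, with forcing $h_n\rme^{-ib}\in\cH_0$. We apply Lemma \ref{lem:mixing}(a) to $f$, and use \eqref{eq:shift} and rotation invariance. With $\tilde h(s)=h_n(s)\rme^{i(b_t-b_s)}$ we obtain
\[
\big|h_n(t)/K-\E[Z^{\tilde h}(t)]\big|\le\varepsilon_f(t)+2\|f_n-f\|_{L^1},
\]
where $\varepsilon_f(t)\to0$ as $t\to\infty$. Next, $\E|\tilde h(s)-h_n(s)|\le K\sqrt{2D_n|t-s|}$, and $h\mapsto Z^h(0)$ is bounded and uniformly continuous. So $\E|Z^{\tilde h}(t)-Z^{h_n}(t)|\to0$ uniformly in $t$. It follows that $h_n(t_n+s)-KZ^{h_n}(t_n+s)\to0$ for every $s$. The claim now follows from the Arzel\`a--Ascoli theorem and the continuity of $Z$.

(b) It is enough to show that every subsequence has a further subsequence along which the conclusion holds. We may thus assume that $h_n(t_n+\cdot)$ converges to a complete solution, which is non-zero. By Proposition \ref{prop:complete}, $K>K_c$ and the free energy of the limit is eventually negative. After adding a constant to $t_n$, we have $\cF^{h_n}(t_n)\to c\in[\cF_*,0)$.

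Fix $c'\in(c,0)$. We claim that $\cF^{h_n}<c'$ on $[t_n,\infty)$ for large $n$. Otherwise, along a subsequence, there is a first time $v_n>t_n$ with $\cF^{h_n}(v_n)=c'$. We may assume that $v_n-t_n\to L\in[0,\infty]$ and that $h_n(v_n+\cdot)$ converges to a complete solution $k$. Since $\cF^k(0)=c'\in(\cF_*,0)$, this solution is of type (c). If $L<\infty$, then $\cF^k(-L)=c<c'$, which contradicts monotonicity. If $L=\infty$, then $\cF^k\le c'$ on $(-\infty,0]$, which contradicts $\cF^k(-\infty)=0$. This proves the claim.

If $u_n-t_n\to\infty$, every limit point of $h_n(u_n+\cdot)$ is therefore a complete solution with free energy at most $c'<0$ on all of $\R$. It must be of type (b).
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}(i)}\label{sec:pfconv}

\begin{proof}
Apply Proposition \ref{prop:noreturn} with $f_n=f$ and $D_n=0$, and let $h$ be the forcing. If $z_t\not\to0$, there are $t_n\to\infty$ with $\liminf|h(t_n)|>0$. Every sequence tending to infinity has a subsequence $(u_n)$ with $u_n-t_n\to\infty$. Hence $K>K_c$ and $|z_t|\to r_*$.

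In both cases $|h(t)|$ converges. So no limit point of $h(t+\cdot)$ is of type (c), and all of them are constant. Apply Lemma \ref{lem:mixing}(b) to $\phi(\omega)f$, where $\phi$ is bounded and continuous. This gives $\int\rme^{il\theta}\phi\,\rmd(\mu_t-\pi_{h(t)})\to0$ for $l\ge1$. The case $l=0$ is trivial, and $l<0$ follows by conjugation. All the measures have second marginal $g$, so they are tight and weak convergence follows.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:stab}}\label{sec:pfstab}

\begin{proof}
By Gr\"onwall's lemma, $z^n\to z$ locally uniformly. Choose $t_n\to\infty$ so slowly that $\sup_{[0,2t_n]}|z^n-z|\to0$. Then $|z^n_{t_n}|\to r_*>0$. By Proposition \ref{prop:noreturn}(b), $|z^n_{u_n}|\to r_*$ for every sequence $u_n\ge2t_n$. Since also $|z_{u_n}|\to r_*$, the theorem follows.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}(ii)}\label{sec:pfdense}

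Openness follows from Theorem \ref{thm:stab} with $D_n=0$ and from part (i). For density we use the linear instability of incoherence. Let $f^\sharp=(1+\cos\theta)g(\omega)/(2\pi)\in\cX$.

\begin{lemma}\label{lem:kick}
Let $K>K_c$ and $f\in\cX\setminus\cS$, and let $f_T$ be the density of $\mu_T$. There are $\varepsilon>0$ and $T_0$ with the following property. For all $T\ge T_0$ and $\eta\in(0,1]$, the solution of \eqref{eq:K} with density $(1-\eta)f_T+\eta f^\sharp$ at time $T$ has an order parameter $z'$ with $\sup_{t\ge T}K|z'_t|>\varepsilon$.
\end{lemma}

\begin{proof}
Since $z_t\to0$, it suffices to derive a contradiction, for small $\varepsilon$ and large $T$, from the bounds $K|z|\le\varepsilon$ on $[T/2,\infty)$ and $K|z'|\le\varepsilon$ on $[T,\infty)$. Below, $o(1)$ refers to $(\varepsilon,T)\to(0,\infty)$ and is uniform in $\eta$. Define
\[
\chi(\tau)=\sup\Big|\int\rme^{il\theta_t^k+i\omega\tau}f\,\rmd\theta\rmd\omega\Big|\le1 ,
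\]
where the supremum is over $l\in\{1,2\}$, $t\ge T$ and $k\in\cH_0$ with $|k|\le\varepsilon$ on $[T/2,\infty)$. By Lemma \ref{lem:mixing}(b) with $H=0$, we have $\chi(\tau)=o(1)$ for each $\tau$.

For $v\in[0,1]$ let $k_v\in\cH_0$ equal $Kz$ on $[0,T)$ and $K(z+v(z'-z))$ on $[T,\infty)$. Let $\vartheta_t^v$ be the phase flow with forcing $k_v$, started at time $T$. Then
\[
z'_t-z_t=\eta\int\rme^{i\vartheta^1_t}(f^\sharp-f_T)+\int_0^1\!\!\int\partial_v\rme^{i\vartheta_t^v}\,f_T\;\rmd v ,
\]
where unmarked integrals are over $\T\times\R$. The first integral differs from $\hat g(t-T)/2$ by at most $\varepsilon(t-T)+\chi(0)$. Differentiating \eqref{eq:R1} with respect to $v$ gives
\[
\partial_v\rme^{i\vartheta^v_t}=\frac K2\int_T^t\rme^{i\omega(t-s)}\exp\Big(-\int_s^t\bar k_v\,\rme^{i\vartheta^v}\Big)\Big[(z'_s-z_s)-\overline{(z'_s-z_s)}\,\rme^{2i\vartheta_s^v}\Big]\rmd s .
\]
The second exponential factor differs from $1$ by at most $\rme^{\varepsilon(t-s)}-1$. So the bounded function $w(\tau)=z'_{T+\tau}-z_{T+\tau}$ satisfies
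\begin{equation}\label{eq:volterra}
w=\frac\eta2\,\hat g+\frac K2\,\hat g*w+R,\qquad|R|\le\eta\rho+K\rho*|w| ,
\end{equation}
where $*$ denotes convolution on $[0,\infty)$ and $\rho(\tau)=\rme^{\varepsilon\tau}-1+\chi(0)+\chi(\tau)$.

Let $\Lambda(\zeta)=\frac K2\int_0^\infty\rme^{-\zeta\tau}\hat g(\tau)\rmd\tau$. By \eqref{eq:mix}, $\hat g>0$ and $\int_0^\infty\hat g=\pi g(0)$. So $\Lambda$ decreases on $(0,\infty)$ from $K/K_c>1$ to $0$, and $\Lambda(\zeta_1)=1$ for some $\zeta_1>0$. The function $1-\Lambda$ has countably many zeros in $\Re\zeta>0$ and tends to $1$ along vertical lines. We can thus fix $\zeta_2\in(0,\zeta_1)$ such that $|1-\Lambda|\ge c>0$ on $\Re\zeta=\zeta_2$.

Let $\|\cdot\|$ be the norm of $L^2([0,\infty),\rme^{-2\zeta_2\tau}\rmd\tau)$. By Plancherel's theorem, $c\|w\|\le\eta\|\hat g\|/2+\|R\|$. By Young's inequality and dominated convergence, $\|R\|\le o(1)(\eta+\|w\|)$. Since $\|w\|<\infty$, these bounds imply $\|R\|=o(1)\eta$. Now take the Laplace transform of \eqref{eq:volterra} at $\zeta_1$. The terms containing $w$ cancel, and
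\[
\frac\eta K=\Big|\int_0^\infty\rme^{-\zeta_1\tau}R(\tau)\,\rmd\tau\Big|\le\frac{\|R\|}{\sqrt{2(\zeta_1-\zeta_2)}}=o(1)\,\eta .
\]
This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of density]
The solution map of \eqref{eq:K} over a finite time is a homeomorphism of $\cX$. Indeed, in either time direction $z$ depends continuously on the data, and the phase flow depends continuously on $z$ in $C^1(\T)$, uniformly in $\omega$. Transport by the flow is an isometry of $L^1$, so continuity follows by approximating the density with continuous functions of compact support.

Let $f\in\cX\setminus\cS$. Apply Lemma \ref{lem:kick} with $T=n$, and with $\eta$ so small that the perturbed solution has at time $0$ a density $f^{(n)}\in\cX$ with $\|f^{(n)}-f\|_{L^1}\le1/n$. Its forcing satisfies $|h_n(t_n)|\ge\varepsilon$ for some $t_n\ge n$. Suppose that $f^{(n)}\notin\cS$ along a subsequence. By part (i) there are $u_n\ge t_n+n$ with $|h_n(u_n)|\le1/n$. This contradicts Proposition \ref{prop:noreturn}(b). So $f^{(n)}\in\cS$ for large $n$.
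\end{proof}

\subsubsection{Proof of Proposition \ref{prop:product}}\label{sec:pfproduct}

\begin{proof}
If $z_0=0$, the free flow $\theta_0+\omega t$ has order parameter $z_0\hat g(t)=0$, so it is the solution. Otherwise, after a rotation by $\pi$ if necessary, we may assume $z_0>0$.

Let $A$ be associated with the real forcing of the solution, and put $A_l(t,p)=\int A(t,p,\rme^{i\theta})^lf_0(\theta)\rmd\theta$. These functions are holomorphic in $p$ and bounded by $1$. They are real for real $p$ because $f_0$ is even. By \eqref{eq:shift}, $z_t=\langle A_1(t,\cdot)\rangle$. Duhamel's formula for \eqref{eq:R1} gives
\[
z_t=z_0\hat g(t)+\int_0^t\Gamma(t,\tau)\,z_{t-\tau}\,\rmd\tau,\qquad\Gamma(t,\tau)=\frac K2\big\langle\rme^{-p\tau}\big(1-A_2(t-\tau,p)\big)\big\rangle .
\]
For $p=\sqrt\lambda>0$, Poisson's formula reads
\[
\frac{1-A_2(s,p)}p=\frac1\pi\int\frac{1-\Re A_2(s,-i\omega)}{\lambda+\omega^2}\,\rmd\omega .
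\]
This function is completely monotone in $\lambda$, and so is $\rme^{-\tau\sqrt\lambda}$. By Lemma \ref{lem:laplace}, $\Gamma\ge0$. Since $\hat g>0$, the function $z$ can have no first zero. So $z_t>0$ for all $t\ge0$.

Suppose that $z_t\to0$. By \eqref{eq:shift} and Lemma \ref{lem:mixing}(b), $\Gamma(t,\tau)\to K\hat g(\tau)/2$ boundedly for each $\tau$ as $t\to\infty$. As $K>K_c$, there are $L$ and $t_0\ge L$ with $\int_0^L\Gamma(t,\tau)\rmd\tau>1$ for all $t\ge t_0$. Thus $z_t>\min_{[t-L,t]}z$ for $t\ge t_0$. The minimum of $z$ over $[t_0-L,t]$ is therefore attained in $[t_0-L,t_0]$ for every $t\ge t_0$. This contradicts $z_t\to0$, and Theorem \ref{thm:main}(i) gives $z_t\to r_*$.
\end{proof}

\end{document}
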